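# Finite-dimensional Chow motives beyond abelian type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kimura–O'Sullivan conjecture for every smooth hypersurface whose monomials satisfy at most one affine relation. This includes the Dwork hypersurfaces in all dimensions. We obtain finite-dimensional Chow motives that are not of abelian type, and K3 surfaces of Picard number one with finite-dimensional motive. The proof writes a high symmetric or exterior power of a motive as an integral over matrices, and shows by linear algebra that the integral vanishes.

## 1. Introduction

Varieties are complex and Chow groups have rational coefficients, unless stated otherwise. A motive $M$ is *even* if $\wedge^kM=0$ for some $k$, and *odd* if $\mathrm{Sym}^kM=0$ for some $k$. It is *finite-dimensional* if it is the sum of an even and an odd motive. Kimura [Ki] and O'Sullivan conjectured that every Chow motive is finite-dimensional.

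### Previous results

The conjecture holds for motives of *abelian type*, those in the rigid pseudo-abelian tensor category generated by curves [Ki]. Bolognesi and Laterveer [BL, Remark 2.3] point out that all known examples are of this type, whereas a very general surface of degree at least five in $\mathbb P^3$ is not [De, §7]. To my knowledge, no example outside this category has been found since.

Among K3 surfaces, the known cases include:

- those of Picard number at least 19 [Pe];
- four-dimensional families of generic Picard number 16 [FF, Gu];
- two nine-dimensional families with an automorphism of order three, of generic Picard number two [BL].

Cyclic cubic fourfolds are treated in [Lat]. I know of no earlier example among K3 surfaces of Picard number one, or among cubic fourfolds with generic Mumford–Tate group. An October 2026 manuscript of OpenAI announcing the Kuga–Satake Hodge conjecture for all K3 surfaces has been withdrawn, and is not used here.

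### New results

An *affine relation* between vectors $m_i$ is a tuple $(\gamma_i)$ with $\sum\gamma_im_i=0$ and $\sum\gamma_i=0$.

**Theorem A.** *Let $X$ be a smooth hypersurface in projective space, or in any smooth projective toric variety. Suppose that the exponents of the monomials in its equation satisfy at most one nonzero affine relation, up to scaling. Then $h(X)$ is finite-dimensional.*

This covers all smooth one-monomial deformations of Fermat and Delsarte hypersurfaces, for example the quintic threefolds $\sum x_i^5=t\,x_0x_1x_2x_3x_4$.

**Theorem B.** *Let $n\ge2$, $d\ge3$ and $(n,d)\ne(2,3)$. For very general $t$, the hypersurface*
$$X_t:\quad x_0^d+x_0x_1^{d-1}+\dots+x_nx_{n+1}^{d-1}+t\,x_{n+1}^d=0$$
*is smooth and has finite-dimensional motive. The Mumford–Tate group of $H^n_{\rm prim}(X_t)$ contains the full special orthogonal or symplectic group. In particular:*

1. *For $d\ge5$, the motive $h(X_t)$ is finite-dimensional and not of abelian type.*
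2. *The quartic $x^4+xy^3+yz^3+zw^3+tw^4=0$ is a K3 surface of Picard number one with finite-dimensional motive.*
3. *There are cubic fourfolds with generic Mumford–Tate group and finite-dimensional motive.*

The method also applies to families with arbitrarily many parameters. We write $\chi(u)$ for the rank one Kummer motive attached to a finite order character $\chi$ and a function $u$.

**Theorem C.** *Let $S_1,\dots,S_r\subset\mathbb C$ be finite sets. Fix $x_0,x_{r+1}\in\mathbb C$ with $x_{r+1}\notin\{x_0\}\cup\bigcup S_i$. Put*
$$\mathcal L=\bigotimes_{i=1}^r\bigotimes_{a\in S_i}\chi_{i,a}(x_i-a)\otimes\bigotimes_{i=0}^r\chi_i(x_i-x_{i+1}),\qquad \chi_0,\dots,\chi_r\ne1,$$
*on the open set $U\subset\mathbb A^r$ where these linear functions are nonzero. Then the compactly supported motive $M_c(U,\mathcal L)$ is even for $r$ even, and odd for $r$ odd.*

These are the mixed motives from whose cohomology Katz constructs rigid local systems [Ka2, Ch. 8].

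**Theorem D.** *Let $p,q$ be nonconstant polynomials, and suppose $q$ has a simple root that is not a root of $p$. Every smooth projective surface birational to $z^N=(x-y)p(x)q(y)$ has finite-dimensional motive.*

We do not prove the conjecture for the very general K3 surface or hypersurface of a given degree. Nor do we construct Kuga–Satake correspondences.

### Method

The motive in Theorem C is built on the affine line by Fourier transforms and rank one twists. We perform the same operations on $k\times k$ matrices. Section 3 shows that a Whittaker integral of the resulting object vanishes for large $k$. Section 4 identifies this integral with a symmetric power. Section 5 passes from mixed motives to Chow motives.

The passage to matrices is modelled on Laumon's sheaf [Lau] and on the Fourier-transform approach to Springer theory [HK]. It was suggested by the automorphic construction of Kloosterman sheaves [HNY] and by the chain matrix models of Itzykson–Zuber and Mehta. Perverse sheaves are not available for motives, so we prove the required compatibilities directly.

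## 2. Motivic integrals

We use coefficients in $\overline{\mathbb Q}$. This is harmless. If $M\otimes L$ is finite-dimensional for a Galois number field $L$, then so is its restriction of scalars $M^{\oplus[L:\mathbb Q]}$, because Galois conjugation and direct sums preserve evenness and oddness.

We use the following facts from [Ki, AK].

- Finite-dimensional motives are stable under sums, summands, tensor products and duals.
- Parities add under tensor product.
- A nonzero finite-dimensional Chow motive has nonzero cohomology.
- A numerically trivial endomorphism of a finite-dimensional Chow motive is nilpotent.

### 2.1. Motives over a base

Let $D(S)$ be the category of constructible Beilinson motives over a variety $S$ [CD]. It has operations $f^*$, $f_!$ and $\otimes$, with base change, the projection formula and localization triangles. We write $\int_yF$ for compactly supported pushforward along the variables $y$, any other variables being parameters. Put $M_c(Y)=\int_Y\mathbf 1$ and $\mathbb L=\mathbf 1(-1)[-2]$. Chow motives embed in $D(\mathbb C)$, with $h(Y)=M_c(Y)$ for $Y$ smooth and projective.

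We need four standard properties. See [CD], and [Jin] for (M4).

**(M1)** If $\pi$ is a torsor under a vector bundle of rank $m$, then $\pi_!\mathbf 1\cong\mathbb L^m$.

**(M2)** An object is zero if its pullback to every geometric point is zero. Geometric points take values in arbitrary algebraically closed extensions of $\mathbb C$.

**(M3)** For the quotient $\pi:Y\to Y/\Gamma$ of a smooth quasi-projective variety by a finite group, $(\pi_!\mathbf 1)^\Gamma=\mathbf 1$.

**(M4)** Let $q:Y\to S$ and $q':Y'\to S$ be proper, with $Y,Y'$ smooth and connected. Then
$$\mathrm{Hom}(q_!\mathbf 1,q'_!\mathbf 1)=CH_{\dim Y'}(Y\times_SY')_{\overline{\mathbb Q}},$$
compatibly with restriction to open subsets of $S$. Moreover, $\mathrm{Hom}(q_!\mathbf 1,q'_!\mathbb L^i[1])=0$ for every integer $i$.

### 2.2. Exponentials

We use the construction of Kontsevich and Soibelman; see [GP] for the motivic setting. Let $p:S\times\mathbb A^1\to S$ be the projection, and form the Verdier quotient
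$$E(S)=D(S\times\mathbb A^1)/p^*D(S).$$
Additive convolution makes $E(S)$ symmetric monoidal. The operations $f^*$ and $f_!$ and their compatibilities pass to $E$.

Pushforward along the zero section gives a tensor functor $\iota:D(S)\to E(S)$ commuting with $f^*$ and $f_!$. We often omit $\iota$. For a function $w$ on $S$, let $\psi(w)\in E(S)$ be the pushforward of $\mathbf 1$ along its graph. Then $\psi(w)\otimes\psi(w')=\psi(w+w')$.

The functor $p^*$ is fully faithful, with left adjoint $p_\sharp=\mathbb L^{-1}\otimes p_!$. Taking the fibre of $F\to p^*p_\sharp F$ identifies $E(S)$ with $\ker p_\sharp$, compatibly with base change. Hence $E(S)$ is idempotent complete and satisfies (M2). In particular:

> An integral over $Y$ vanishes if the integrals over all geometric fibres of some morphism $Y\to B$ vanish.

**Lemma 2.1.**

(a) *The functor $\iota$ kills no nonzero object. It is surjective on morphisms between objects of the form $q_!\mathbb L^i$, with $q$ as in (M4).*

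(b) *Let $\pi:A\to S$ be a torsor under a vector bundle of rank $m$, and let $w$ be affine-linear on its fibres. Let $i:Z\to S$ be the closed locus where $w$ is constant on the fibre. Then $\pi_!\psi(w)\cong i_!\psi(w|_Z)\otimes\mathbb L^m$.*

*Proof.* (a) If $0_*M\cong p^*N$, restriction to the section $1$ gives $N=0$, so $M=0$. The description of $E(S)$ as $\ker p_\sharp$ gives an exact sequence
$$\mathrm{Hom}_D(M,N)\to\mathrm{Hom}_E(\iota M,\iota N)\to\mathrm{Hom}_D(M\otimes\mathbb L^{-1},N[1]).$$
For the objects in question, the last group is zero by (M4).

(b) Off $Z$, the map $(\pi,w)$ is an affine bundle over $S\times\mathbb A^1$. The pushforward of $\mathbf 1$ is therefore constant, hence zero in $E$. Over $Z$, apply (M1). Conclude by localization. ∎

For a vector space $V$ with a nondegenerate symmetric pairing, put
$$\Phi^\pm F(y)=\int_{x\in V}F(x)\,\psi(\pm\langle x,y\rangle).$$
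Lemma 2.1(b) gives $\Phi^\mp\Phi^\pm\cong\mathbb L^{\dim V}\otimes-$. Thus $\Phi^\pm$ are equivalences, also with parameters.

### 2.3. Kummer and Gauss motives

For a character $\chi$ of $\mu_N$, we also write $\chi$ for the corresponding summand of $[N]_!\mathbf 1$ on $\mathbb G_m$, extended by zero to $\mathbb A^1$. The trivial character is extended by zero as well. We have $\chi(uv)=\chi(u)\otimes\chi(v)$. If $\chi\neq1$, then $\int\chi=0$, since $[N]$ induces an automorphism of $M_c(\mathbb G_m)$.

Put $g(\chi)=\int_y\chi(y)\psi(y)$. This object is **odd and invertible**.

Indeed, (M3) gives $\mathrm{Sym}^2g(\chi)=\int_{e_1,e_2}\chi(e_2)\psi(e_1)=0$, where the $e_i$ are the elementary symmetric functions. Also $g(1)=\mathbf 1[-1]$. For $\chi\ne1$,
$$g(\chi)\otimes g(\chi^{-1})=\int_v\chi(v)\int_{y\ne0}\psi((v+1)y)\cong\mathbb L,$$
because adding the locus $y=0$ changes nothing.

Rescaling $y$, and using $\int\chi^{-1}=0$ at $z=0$, gives
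$$\int_y\chi^{-1}(y)\psi(yz)\cong g(\chi^{-1})\otimes\chi(z)\qquad(\chi\ne1).\tag{1}$$

## 3. A vanishing theorem for matrix integrals

For any character $\rho$, possibly trivial, define an operation on $E(\mathbb A^1)$ by
$$C_\rho F=\Phi^-(\rho\otimes\Phi^+F),\qquad C_\rho F(x')=\int_{x,y}F(x)\rho(y)\psi\big(y(x-x')\big).$$
Take $S_i$, $\chi_{i,a}$ and $x_0$ as in Theorem C, allowing $r=0$, and write $b=x_{r+1}$. Let $T_i$ be the operation of tensoring with $\bigotimes_{a\in S_i}\chi_{i,a}(x-a)$. For arbitrary characters $\rho_0,\dots,\rho_r$, put
$$F=C_{\rho_r}T_r\,C_{\rho_{r-1}}\cdots T_1\,C_{\rho_0}\,\delta_{x_0},\qquad J=F(b)\in E(\mathbb C).\tag{2}$$
Here $\delta_{x_0}$ is the unit object supported at $x_0$. Let $\nu=r+1+\sum|S_i|$.

**Theorem 3.1.** *We have $\mathrm{Sym}^kJ=0$ for $k\ge2^{\nu+1}$.*

This implies Theorem C. Taking $\rho_i=\chi_i^{-1}$, formula (1) gives
$$J=\iota M_c(U,\mathcal L)\otimes\bigotimes_{i=0}^rg(\rho_i).$$
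The $r+1$ Gauss factors are odd and invertible, and $\iota$ kills no nonzero object.

The proof of Theorem 3.1 occupies this section and the next. Fix $k\ge2^{\nu+1}$. Let $\mathfrak g$ be the space of $k\times k$ matrices, with pairing $\mathrm{tr}(XY)$. Let $\mathfrak b$ and $\mathfrak n$ be the upper triangular and strictly upper triangular matrices, so that $\mathfrak n^\perp=\mathfrak b$. Let $f$ have ones just below the diagonal and zeros elsewhere. We identify scalars with scalar matrices.

Define $G\in E(\mathfrak g)$ by the formula for $F$ in (2), with these changes:

- the Fourier transforms are taken on $\mathfrak g$;
- $\chi(x-a)$ becomes $\chi(\det(X-a))$;
- $\rho(y)$ becomes $\rho(\det Y)$.

For $H\in E(\mathfrak g)$, put
$$\mathrm{Wh}(H)=\int_{X\in b+\mathfrak n}H(X)\,\psi(\mathrm{tr}\,fX).$$

**Proposition 3.2.** $\mathrm{Wh}(G)=0$.

The idea is to cut the domain of integration into affine subspaces on which the determinants are constant, using only conditions of small rank. Let $R_s$ denote the set of matrices of rank at most $s$.

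**Lemma 3.3.** *Let $A\subset\mathfrak g$ be an affine subspace with direction $V$, over an algebraically closed field. Suppose that $\det(X-\theta)$ is a nonzero constant on $A$ for some $\theta\in R_s$. Then there is a morphism from $A$ to an affine space such that each nonempty geometric fibre*

- *is an affine subspace on which $\det X$ is constant, and*
- *has direction $V_1$ with $V_1^\perp\subset V^\perp+R_s$.*

*Proof.* Write $\theta=BC$, with $B$ of size $k\times s$ and $C$ of size $s\times k$. Put $u(X)=(X-\theta)^{-1}B$. Then
$$\det X=\det(X-\theta)\det\big(1+Cu(X)\big).$$
The fibre over $u$ is defined in $A$ by the linear equation $(X-\theta)u=B$. Its direction is $V\cap\{Z:Zu=0\}$. The orthogonal of $\{Z:Zu=0\}$ consists of the matrices $uC'$, which have rank at most $s$. ∎

A *pair of level $s$* consists of affine subspaces $A=X_0+V$ and $A'=Y_0+V^\perp$ of $\mathfrak g$, over an algebraically closed extension of $\mathbb C$, such that
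$$A\subset b+\mathfrak n+R_s,\qquad A'\subset f+\mathfrak b+R_s.$$
These are inclusions of constructible sets, so they persist under field extension. Call $H\in E(\mathfrak g)$ *$s$-null* if, for every pair of level $s$,
$$\int_{X\in A}H(X)\,\psi(\mathrm{tr}\,XY_0)=0.\tag{3}$$
Changing $Y_0$ within $A'$ only multiplies this integral by an invertible object. Condition (3) is equivalent to
$$\int_{Y\in A'}\Phi^+H(Y)\,\psi(-\mathrm{tr}\,X_0Y)=0.\tag{4}$$
To see this, expand $\Phi^+H$ and integrate over $Y$ first. By Lemma 2.1(b), the two integrals differ by an invertible factor.

**Lemma 3.4.** *Suppose that $H$ is $(2s+2)$-null. Then the following objects are $s$-null:*

(a) *$H\otimes\chi(\det(X-a))$, for $a\neq b$;*

(b) *$\Phi^-\big(\rho(\det Y)\otimes\Phi^+H\big)$.*

*Proof.* Fix a pair $(A,A')$ of level $s$.

(a) We verify (3) fibre by fibre, keeping $Y_0$ fixed. First pass to a geometric fibre of $A\to\mathfrak g/\mathfrak n$. This replaces $V$ by $V\cap\mathfrak n$ and $A'$ by $A'+\mathfrak b$, so the pair still has level $s$. Now $A\subset\theta+b+\mathfrak n$ for a single $\theta\in R_s$. On $A$,
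$$\det(X-a-\theta)=(b-a)^k\ne0.$$
Apply Lemma 3.3 to $A-a$. Each fibre belongs to a pair of level $2s$, and $\chi(\det(X-a))$ is constant on it. The integral over the fibre therefore vanishes.

(b) We verify (4), keeping $X_0$ fixed. Pass to a geometric fibre of $A'\to\mathfrak g/\mathfrak b$. This replaces $A$ by $A+\mathfrak n$ and preserves the level. Now $A'\subset\theta+f+\mathfrak b$ for a single $\theta\in R_s$.

Next pass to a geometric fibre of the map sending $Y$ to its first row. This enlarges $A$ by matrices supported in the first column, giving a pair of level $s+1$. Change the first row of $\theta$ so that $Y-\theta$ has first row $(0,\dots,0,1)$ for all $Y\in A'$. Then $\theta\in R_{s+1}$, and still $Y-\theta\in f+\mathfrak b$. Expansion along the first row gives
$$\det(Y-\theta)=(-1)^{k-1}.$$
Apply Lemma 3.3 to $A'$. Each fibre belongs to a pair of level $2s+2$, and $\rho(\det Y)$ is constant on it. The integral over the fibre vanishes by (4) for $H$. ∎

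*Proof of Proposition 3.2.* Since $x_0\ne b$, every matrix in $x_0-b+\mathfrak n$ is invertible. Thus $x_0\notin b+\mathfrak n+R_{k-1}$, and $\delta_{x_0}$ is $(k-1)$-null. In particular, it is $(2^{\nu+1}-2)$-null.

The object $G$ is obtained from $\delta_{x_0}$ by $\nu$ operations as in Lemma 3.4, so it is $0$-null. Apply (3) to the pair $(b+\mathfrak n,\ f+\mathfrak b)$. ∎

## 4. The matrix integral is a symmetric power

Put $\mathfrak t=\mathbb A^k$, $W=\mathfrak S_k$, $\mathfrak c=\mathfrak t/W$ and $\ell=\dim\mathfrak n$. The characteristic polynomial gives a map $\mathfrak g\to\mathfrak c$.

Let $\widetilde{\mathfrak g}$ be the smooth variety of pairs $(X,\beta)$, where $\beta$ is a Borel subalgebra containing $X$. Let $\bar X\in\mathfrak t$ be the list of eigenvalues of $X$, ordered by $\beta$. The map
$$q:\widetilde{\mathfrak g}\to\mathfrak g\times\mathfrak t,\qquad (X,\beta)\mapsto(X,\bar X)$$
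is proper. Put $\mathcal S=q_!\mathbf 1$. This object is supported on $\mathfrak g\times_{\mathfrak c}\mathfrak t$.

Stratify $\widetilde{\mathfrak g}\times_{\mathfrak g}\widetilde{\mathfrak g}$ by the relative position $w\in W$ of the two Borel subalgebras. Each stratum is a vector bundle of rank $k+\ell-\mathrm{length}(w)$ over an orbit of dimension $\ell+\mathrm{length}(w)$. It is therefore irreducible of dimension $k^2$. It meets the regular semisimple locus, and on it the two eigenvalue lists differ by $w$.

By (M4), each $\mathrm{Hom}(w^*\mathcal S,\mathcal S)$ is thus one-dimensional, and is detected over the regular semisimple locus. There $q$ is a closed embedding with $W$-stable image. The evident equivariant structure consequently extends uniquely to isomorphisms $w^*\mathcal S\cong\mathcal S$ satisfying the cocycle condition. This notion of equivariance, in the homotopy category, is all we need.

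For an equivariant object $P\in E(\mathfrak t)$, the object
$$I(P)(X)=\int_{t\in\mathfrak t}\mathcal S(X,t)\otimes P(t)$$
of $E(\mathfrak g)$ carries an action of $W$.

**Lemma 4.1.** *There are one-dimensional characters $\varepsilon,\omega$ of $W$, independent of $P$, and equivariant isomorphisms:*

(a) $I(\mathbf 1)^W\cong\mathbf 1$;

(b) $I(P\otimes K|_{\mathfrak t})\cong I(P)\otimes K|_{\mathfrak g}$ *for* $K\in E(\mathfrak c)$;

(c) $\Phi^\pm I(P)\cong I(\Phi^\pm P)\otimes\mathbb L^\ell\otimes\varepsilon$;

(d) $\mathrm{Wh}(I(P))\cong P(b,\dots,b)\otimes\mathbb L^\ell\otimes\omega$.

*Proof.* (a) Let $\pi:\widetilde{\mathfrak g}\to\mathfrak g$ be the projection, so that $I(\mathbf 1)=\pi_!\mathbf 1$. Consider the unit and trace maps $\mathbf 1\to\pi_!\mathbf 1\to\mathbf 1$. Over the regular semisimple locus, their two composites are $k!$ and $\sum_ww$. By (M4) and the stratification above, these identities hold everywhere.

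(b) Apply the projection formula on $\mathfrak g\times_{\mathfrak c}\mathfrak t$.

(c) The functors $\Phi^+I$ and $I\Phi^+$ have the equivariant kernels
$$\mathcal S_1(Y,t)=\int_X\mathcal S(X,t)\psi(\mathrm{tr}\,XY),\qquad \mathcal S_2(Y,t)=\int_u\mathcal S(Y,u)\psi(\langle u,t\rangle).$$
To compute $\mathcal S_1$, first fix $(\beta,t,Y)$ and integrate over $\{X\in\beta:\bar X=t\}$. This is a torsor under the nilradical of $\beta$. The function $\mathrm{tr}\,XY$ is constant on it exactly when $Y\in\beta$, and its value is then $\langle\bar Y,t\rangle$. Lemma 2.1(b) gives $\mathcal S_1\cong\mathcal S_2\otimes\mathbb L^\ell$.

Partial Fourier transform is an equivalence, so Lemma 2.1(a) gives
$$\mathrm{End}(\mathcal S_2)=\mathrm{End}(\iota\mathcal S)=\overline{\mathbb Q}.$$
Two equivariant structures on such an object differ by a character $\varepsilon$. This proves the assertion for $\Phi^+$. The same character works for $\Phi^-=[-1]^*\Phi^+$, since $I$ commutes equivariantly with $[-1]^*$.

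(d) Over $b+\mathfrak n$, the object $\mathcal S$ is supported at the $W$-fixed point $(b,\dots,b)$ of $\mathfrak t$. Hence $\mathrm{Wh}(I(P))\cong P(b,\dots,b)\otimes\Omega$ equivariantly, where
$$\Omega=\int_\beta\int_{X\in\mathfrak n\cap\beta}\psi(\mathrm{tr}\,fX).$$
Use the Bruhat decomposition of the flag variety. The form $\mathrm{tr}\,fX$ on $\mathfrak n$ is invariant under upper unitriangular conjugation. If $w$ is not the longest element, then $\mathfrak n\cap w\mathfrak bw^{-1}$ contains a simple root space, so the cell of $w$ contributes zero. On the big cell, $\mathfrak n\cap\beta=0$. Thus $\Omega\cong\mathbb L^\ell$, and $W$ acts on it through a character $\omega$. ∎

*Proof of Theorem 3.1.* Give $F^{\boxtimes k}$ its permutation structure. By the Künneth formula, it is obtained from $\psi(x_0\sum y_j)$ by $2r+1$ Fourier transforms on $\mathfrak t$, interspersed with twists by objects $\rho(\prod y_j)$ and $\chi(\prod(t_j-a))$.

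The initial object and all the twists are pulled back from $\mathfrak c$. Their counterparts on $\mathfrak g$ are $\psi(x_0\,\mathrm{tr}\,Y)=\Phi^+\delta_{x_0}$, $\rho(\det Y)$ and $\chi(\det(X-a))$. Since $\varepsilon^2=1$, parts (a)–(c) of Lemma 4.1 identify $G$ with the $\varepsilon$-isotypic part of $I(F^{\boxtimes k})$, up to a power of $\mathbb L$.

The stalk of $F^{\boxtimes k}$ at $(b,\dots,b)$ is $J^{\otimes k}$ with its permutation action. By part (d) and Proposition 3.2, the $\varepsilon\omega$-isotypic part of $J^{\otimes k}$ is zero.

To determine $\varepsilon\omega$, apply this conclusion with the same $k$ and with $r=0$. Then $J\cong g(\rho_0)$ is odd and invertible, so $J^{\otimes k}$ is nonzero and sign-isotypic. Therefore $\varepsilon\omega$ is the trivial character. ∎

This also completes the proof of Theorem C.

## 5. From mixed motives to Chow motives

Finite-dimensionality is not preserved by arbitrary cones, so passing to a compactification needs an argument.

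The weight complex functor $D(\mathbb C)\to K^b(\mathrm{Chow})$ is exact and symmetric monoidal, and it is the identity on Chow motives [Bo, Ao]. Let $\mathcal K\subset D(\mathbb C)$ consist of the objects whose weight complex is homotopy equivalent to a bounded complex of finite-dimensional Chow motives.

This is a thick subcategory, stable under tensor products and duals. It contains the motives of tori and of all curves. A Chow motive in $\mathcal K$ is finite-dimensional, being a retract of the degree zero term of such a complex.

**Proposition 5.1.** *Let $P$ be a Chow motive, and let $A\to P$ and $P\to B$ be morphisms in $D(\mathbb C)$ whose cones lie in $\mathcal K$. If $A$ and $B$ are both even, or both odd, then $P$ is finite-dimensional.*

If $P$ is self-dual up to a power of $\mathbb L$, the first morphism supplies the second by duality.

*Proof.* We treat the even case. For the odd case, exchange $\wedge$ with $\mathrm{Sym}$, even with odd, and rows with columns.

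**Step 1: removing finite-dimensional summands.** Split off nonzero finite-dimensional summands of $P$ for as long as possible. Each has nonzero cohomology, so the process stops. The hypotheses pass to the remaining summand. We may thus assume that $P$ has no nonzero finite-dimensional summand.

Then any composite $c:O'\to P\to O$, with $O$ and $O'$ finite-dimensional, is numerically trivial. Otherwise some $gc\in\mathrm{End}(O')$ has nonzero trace, and is not nilpotent. By the nilpotence theorem, $gc$ satisfies a polynomial equation. Some polynomial in $gc$ without constant term is therefore a nonzero idempotent. It factors through $P$, so its image is a summand of $P$, a contradiction.

**Step 2: two splittings.** In $K^b(\mathrm{Chow})$, write
$$B=\mathrm{Cone}(Z'\to P),\qquad A=\mathrm{Cone}(P\to Z)[-1],$$
where $Z$ and $Z'$ have finite-dimensional terms. Let $d':O'\to P$ and $d:P\to O$ be the degree zero components of these maps.

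In the complex $\wedge^jB$, the object $\wedge^jP$ is a subcomplex. The only component of the differential landing in it is the multiplication map induced by $d'$. For large $j$, the complex $\wedge^jB$ is contractible, so this map has a section. Arguing dually for $A$, we find $e$ such that, for all $j>e$,
$$O'\otimes\wedge^{j-1}P\to\wedge^jP\ \text{ is split surjective},\qquad \wedge^jP\to O\otimes\wedge^{j-1}P\ \text{ is split injective}.\tag{5}$$

The $m$-fold iterate of the first map factors through $\wedge^mO'\otimes\wedge^{j-m}P$. For large $m$, every summand of $\wedge^mO'$ involves the odd part of $O'$. The same holds for $O$. After increasing $e$, we may therefore assume in (5) that $O$ and $O'$ are odd.

**Step 3: two tensor ideals.** Put $c=dd'$, $j=2e+1$ and $N=\wedge^jP$. Write $(u)$ for the tensor ideal of morphisms generated by $u$. Iterating (5) gives a split surjection followed by a split injection,
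$$O'^{\otimes(e+1)}\otimes P^{\otimes e}\to N\to O^{\otimes(e+1)}\otimes P^{\otimes e}.$$
Expand the antisymmetrizer in this composite. Every permutation of $2e+1$ places sends one of the first $e+1$ places to one of the first $e+1$ places. So every term contains $c$ as a tensor factor, and $\mathrm{id}_N\in(c)$. As $\mathrm{id}_N$ is idempotent,
$$\mathrm{id}_N\in(c^{\otimes m})\quad\text{for every }m\ge1.\tag{6}$$

Since $O$ is odd, the Schur functor $S_\lambda O$ vanishes unless $\lambda$ has a bounded number of columns. For large $m$, the equivariant map $c^{\otimes m}$ therefore factors through a sum of objects $S_\lambda P$ for which $\lambda$ has at least $j$ rows. Each of these is a summand of $N\otimes P^{\otimes(m-j)}$. For such an $m$, (6) gives
$$c^{\otimes m}\in(\mathrm{id}_N)\subset(c^{\otimes2m}).$$

**Step 4: nilpotence.** By duality, regard $c^{\otimes m}$ as a morphism $u:\mathbf 1\to Q$, where $Q=(O'^\vee\otimes O)^{\otimes m}$ is finite-dimensional. The last inclusion says that $u=g\circ(u\otimes u)$ for some $g:Q\otimes Q\to Q$. Thus $u=\theta\circ u$, where $\theta=g\circ(u\otimes\mathrm{id}_Q)$.

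By Step 1, $\theta$ is numerically trivial, hence nilpotent. So $u=0$, and (6) gives $\wedge^jP=0$. ∎

*Proof of Theorem D.* Let $V$ be the open part $z\ne0$ of the surface, and let $X$ be a smooth projective $\mu_N$-equivariant compactification. The $\chi$-part of $M_c(V)$ is
$$\int_{x,y}\chi(p(x))\,\chi(x-y)\,\chi(q(y)).$$
For $\chi\ne1$, this is even by Theorem C with $r=2$. Here we take $x_0$ to be a root of $p$, and $x_3$ to be the given simple root of $q$.

The motive $\bigoplus_{\chi\ne1}h(X)_\chi$ is self-dual up to twist, and $X\setminus V$ is a curve. Proposition 5.1 shows that this motive is finite-dimensional. The invariant part of $M_c(V)$ is the motive of an open subset of the plane, so the invariant part of $h(X)$ lies in $\mathcal K$. Finally, blowing up points does not affect finite-dimensionality. ∎

## 6. Proof of Theorem A

Write $*$ for multiplicative convolution with compact support on $E(\mathbb G_m)$, and put $K_\chi(y)=\chi(y)\psi(y)$. A *translate* of an object is its pullback under multiplication by a constant.

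We need a motivic form of the Gauss multiplication formula. The symmetric power argument follows an idea of Terasoma; see also [OY].

**Lemma 6.1.** *For $m\ge1$, the convolution of the $m$ objects $K_\eta$ with $\eta^m=\chi$ is a translate of $[m]_!K_\chi\otimes\Gamma_m$. Here $\Gamma_m\in E(\mathbb C)$ is invertible, of parity $m-1$. Both $\Gamma_m$ and the translation depend only on $m$.*

*Proof.* Twisting by a character commutes with convolution, so we may assume $\chi=1$. We compute in two ways the $m$-th symmetric convolution power of
$$[m]_!\,\psi(y^m)=\bigoplus_{\eta^m=1}K_\eta.$$

By (M3), the $j$-th symmetric convolution power of $K_\eta$ is the pushforward of $\eta(e_j)\psi(e_1)$ along $e_j$. It vanishes for $j\ge2$. So the right side gives the convolution of all the $K_\eta$.

The left side gives the pushforward of $\psi(\sum y_i^m)$ from $\mathbb G_m^m/\mathfrak S_m$ along $e_m^m$. Newton's identity has the form
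$$\sum y_i^m=(-1)^{m-1}m\,e_m+Q(e_1,\dots,e_{m-1}).$$
We obtain a translate of $[m]_!K_1\otimes\Gamma_m$, where $\Gamma_m=\int\psi(Q)$.

Integrating both results over $\mathbb G_m$ gives $g(1)\otimes\Gamma_m\cong\bigotimes_\eta g(\eta)$. This proves the assertions about $\Gamma_m$. ∎

**Proposition 6.2.** *Suppose $m_1,\dots,m_N\in\mathbb Z^n$ are distinct and satisfy at most one nonzero affine relation, up to scaling. For general coefficients $c_i$, the zero locus $U\subset\mathbb G_m^n$ of $\varphi=\sum c_ix^{m_i}$ satisfies $M_c(U)\in\mathcal K$.*

*Proof.* We use induction on $n$, the case $n=0$ being trivial. If the $m_i$ do not affinely span $\mathbb R^n$, then $U$ is the product of a torus and a zero locus of the same kind in a smaller torus. So assume that they span.

**Step 1: the object $H=\int_{(x,s)\in\mathbb G_m^{n+1}}\psi(s\varphi(x))$ is even or odd.**

Consider the map to $\mathbb G_m^N$ given by $y_i=c_isx^{m_i}$. If there is no relation, it is a translate of an isogeny. Then $H$ is a direct sum of products of $N$ Gauss motives, and we are done.

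Otherwise, let $\gamma\in\mathbb Z^N$ be a primitive relation. The map is a translate of an isogeny onto the coset $y^\gamma=c^\gamma$ of a subtorus. So $H$ is a finite sum of objects
$$\int_{y^\gamma=c^\gamma}\ \bigotimes_iK_{\chi_i}(y_i).\tag{7}$$
The indices with $\gamma_i=0$ contribute Gauss motives. The others contribute the stalk at $c^\gamma$ of the convolution of the objects $[\gamma_i]_!K_{\chi_i}$.

Put $v=\sum_{\gamma_i>0}\gamma_i=-\sum_{\gamma_i<0}\gamma_i$. By Lemma 6.1, the object (7) is, up to an invertible factor, the stalk at $z=\lambda c^\gamma$ of a convolution of $v$ objects of the form
$$B_{\alpha,\beta}=\big(\alpha(y)\psi(-y)\big)*[-1]_!K_\beta.$$
Here $[-1]$ denotes inversion on $\mathbb G_m$. The constant $\lambda$ and the parity of the invertible factor depend only on $\gamma$. Since the coefficients are general, $z\ne1$.

For any $F\in E(\mathbb G_m)$, we have
$$(F*B_{\alpha,\beta})(x')=\int_{xu/w=x'}F(x)\,\alpha(u)\beta(w)\,\psi(w-u).$$
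Substituting $w=yx$ and $u=yx'$ gives
$$F*B_{\alpha,\beta}=\alpha\otimes C_{\alpha\beta}(\beta\otimes F).$$
Our stalk is therefore an object $J$ as in (2), with $r=v-1$, $x_0=1$, $S_i=\{0\}$ and $b=z$. It is odd by Theorem 3.1. Thus the summands (7) are all even or all odd.

**Step 2: comparison with $M_c(U)$.** Localization at $s=0$ gives a triangle in $E(\mathbb A^1)$,
$$\int_{s\ne0}\psi(sw)\longrightarrow\delta_0\otimes\mathbb L\longrightarrow\mathbf 1.$$
By Lemma 2.1(a), the second arrow comes from $D(\mathbb A^1)$. Complete it to a triangle there, pull back by $\varphi$, and integrate. This gives a triangle in $D(\mathbb C)$,
$$A\longrightarrow M_c(U)\otimes\mathbb L\longrightarrow M_c(\mathbb G_m^n),\qquad \iota A\cong H.\tag{8}$$
By Step 1, $A$ is even or odd.

**Step 3: compactification.** Choose a smooth projective toric variety whose fan refines the normal fan of the Newton polytope of $\varphi$. For general coefficients, the closure $\bar U$ is smooth by Bertini's theorem. Its intersections with the boundary orbits are defined by subsums of $\varphi$ in tori of smaller dimension. By induction, $M_c(\bar U\setminus U)\in\mathcal K$.

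The composite $A\otimes\mathbb L^{-1}\to M_c(U)\to h(\bar U)$ therefore has cone in $\mathcal K$. By Poincaré duality and Proposition 5.1, $h(\bar U)$ is finite-dimensional. Hence $M_c(U)\in\mathcal K$. ∎

*Proof of Theorem A.* Suppose first that the coefficients of the equation are general. The intersection of $X$ with a torus orbit is either the whole orbit or a zero locus covered by Proposition 6.2. Thus $h(X)\in\mathcal K$, so $h(X)$ is finite-dimensional.

Finite-dimensionality passes from the very general fibre of a smooth projective family to every fibre. Indeed, it then holds for the geometric generic fibre. Specialization of cycles respects products and composition, so it preserves the even and odd projectors and the two vanishing relations. ∎

## 7. Proof of Theorem B

Roberts and Rodriguez Villegas [RV] observed that the whole primitive cohomology of a hypersurface can be hypergeometric. We verify this for our pencil.

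**Smoothness.** At a point of $X_0$, let $j$ be the largest index with $x_j\neq0$. If $j=0$, the derivative in $x_0$ is nonzero. If $j>0$ and the derivative in $x_j$ vanishes, then $x_{j-1}=0$, so the derivative in $x_{j-1}$ equals $x_j^{d-1}\ne0$. Thus $X_0$ is smooth, and so is the general $X_t$.

**Finite-dimensionality.** Put $e=d-1$ and $M=n+1$. The exponents have exactly one relation up to scaling:
$$\gamma=\big(-1,\ d,\ d(-e),\ \dots,\ d(-e)^{M-1},\ (-e)^M\big).$$
So Theorem A applies to every smooth $X_t$.

**The local system.** Let all the coefficients $c$ vary in the torus. Rescaling coordinates makes each member isomorphic to some $X_t$. The last $n+2$ exponents have determinant $\pm d$, so they form a basis of the lattice of exponents of degree divisible by $d$. Hence only one summand occurs in (7), and its characters are trivial.

The computations (7) and (8) hold equally for holonomic $\mathcal D$-modules, with $c$ as a parameter and $\psi$ the exponential module. There the convolution is the classical hypergeometric module [Ka1, Chs. 3 and 5]. Apart from rank one constituents, it has a single irreducible constituent $\mathcal H$ on $z\ne0,1$. The two parameter multisets of $\mathcal H$ are the zeros and the poles of
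$$R(T)=\prod_i\big(T^{|\gamma_i|}-1\big)^{\operatorname{sign}\gamma_i}.$$

The strata outside the open torus involve only affinely independent monomials. Their families become constant after an isogeny of the coefficient torus, so they contribute only rank one constituents. Thus the pullback of $\mathcal H$ under $z=\lambda c^\gamma$ is a constituent of $H^n_{\rm prim}$, provided its rank exceeds one.

Every zero or pole of $R$ can be written uniquely as $\xi\eta$, with $\xi\in\mu_d$ and $\eta\in\mu_{e^M}$. Let $j\geq0$ be minimal with $\eta^{e^j}=1$. If $\xi\ne1$, the order of $R$ at $\xi\eta$ is $\sum_{i=j+1}^M(-1)^{i-1}$. If $\xi=1$, one adds $(-1)^M$ to this sum, and subtracts a further $1$ when $j=0$.

It follows that one parameter multiset $\mathcal A$ is contained in $\mu_{e^M}$. The other is
$$\mathcal B=\{\xi\eta:\ \xi\ne1,\ \ j\equiv M-1\bmod2\},$$
with all multiplicities equal to one. Therefore
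$$\operatorname{rank}\mathcal H=|\mathcal B|=e\,(e^{M-1}-e^{M-2}+\dots\pm1)=\frac{e^{n+2}+(-1)^ne}{d}.$$
This is the primitive Betti number of $X_t$. So $H^n_{\rm prim}$ is the pullback of $\mathcal H$. Since $\gamma$ is primitive, the two local systems have the same monodromy group $\Pi$.

For the quartic, for example, $R=\phi_2\phi_4\phi_{18}\phi_{36}/(\phi_1\phi_3\phi_{27})$ in terms of cyclotomic polynomials, and the rank is $21$.

**The monodromy group.** The group $\Pi$ is absolutely irreducible, so the intersection form is its only invariant bilinear form up to scalars. This form is alternating for $n$ odd. For $n$ even it is indefinite, by the Hodge–Riemann relations and the exclusion of cubic surfaces. A finite group would preserve a definite symmetric form, so $\Pi$ is infinite.

We now use the classification of Beukers and Heckman [BH, Theorems 5.3, 5.8 and 6.5]. Consider an infinite irreducible hypergeometric group whose parameters are roots of unity. Its Zariski closure contains $SL$, $SO$ or $Sp$, unless multiplication by some root of unity $\zeta\ne1$ preserves both parameter multisets.

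Suppose such a $\zeta$ exists. We may take it to have prime order. As it preserves $\mathcal A$, it lies in $\mu_{e^M}$, hence in $\mu_e$. But for $\xi\in\mu_d\setminus\{1\}$, exactly one of $\xi$ and $\xi\zeta$ lies in $\mathcal B$. This is a contradiction.

Since $\Pi$ preserves the intersection form, the identity component of its closure is the full $SO$ or $Sp$. The Mumford–Tate group of a very general fibre contains this component [De, Proposition 7.5]. This proves the main assertion of Theorem B, and parts (2) and (3).

**Non-abelian type.** We follow [De, §7]. If $h(X_t)$ were of abelian type, the Mumford–Tate Lie algebra of $H=H^n_{\rm prim}(X_t)$ would be a quotient of that of an abelian variety. It would then have only the Hodge types $(-1,1)$, $(0,0)$ and $(1,-1)$.

However, it contains $(\wedge^2H)(n)$ for $n$ even, and $(\mathrm{Sym}^2H)(n)$ for $n$ odd. For $d\ge5$, either $H$ has Hodge level at least three, or it has level two and its outer Hodge numbers exceed one. In both cases a type $(p,-p)$ with $p\ge2$ occurs. This proves part (1). ∎

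## 8. Consequences

For $X$ as in Theorem A or D, every numerically trivial self-correspondence of every power of $X$ is nilpotent. We record two further consequences.

**Corollary 8.1.** *Let $S$ be a smooth quartic as in Theorem A, for instance one of the Picard number one surfaces of Theorem B. For every $m$, the subring of $CH^*(S^m)$ generated by divisors and diagonals injects into cohomology.*

*Proof.* This statement was conjectured by Voisin for all K3 surfaces. Yin [Yin] proved it for every K3 surface with finite-dimensional motive. ∎

**Corollary 8.2.** *Let $X\subset\mathbb P^3$ be a smooth surface over $\mathbb F_q$ whose monomials satisfy the hypothesis of Theorem A. Then Parshin's conjecture holds for $X$: we have $K_i(X)\otimes\mathbb Q=0$ for all $i>0$.*

*Proof.* Lift the coefficients to characteristic zero, apply Theorem A, and specialize. After a finite extension of $\mathbb F_q$, which is harmless by transfer, $h(X)=\mathbf 1\oplus h^2\oplus\mathbb L^2$ is finite-dimensional.

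We now use Geisser's argument [Ge]. By nilpotence, the Frobenius of $h^2$ is killed by a power of its characteristic polynomial on $H^2$. The roots of this polynomial have absolute value $q$. Frobenius acts by $q^j$ on motivic cohomology of weight $j$, so $h^2$ has rational motivic cohomology only in weight one. In that weight, $H^m(X,\mathbb Q(1))=0$ for $m\ne2$. The Tate summands contribute no rational higher $K$-groups, by Quillen's computation for finite fields. ∎
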